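\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\A{\mathbb A}
\def\bG{\mathbf G}\def\bH{\mathbf H}\def\bM{\mathbf M}\def\bR{\mathbf R}
\def\bN{\mathbf N}\def\bU{\mathbf U}\def\bX{\mathbf X}\def\bY{\mathbf Y}
\def\bD{\mathbf D}\def\bE{\mathbf E}\def\cC{\mathcal C}
\def\gfr{\mathfrak g}\def\hfr{\mathfrak h}\def\mfr{\mathfrak m}
\def\hh{\mathsf h}\def\Ht{\mathsf H}\def\vare{\varepsilon}
\DeclareMathOperator\Log{Log}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Br{Br}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\End{End}
\DeclareMathOperator\dist{dist}
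\DeclareMathOperator\rk{rk}

\begin{document}
\title[Translates and integral points]{Translates of homogeneous measures and Manin's conjecture for integral points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{22E40, 11G35, 14G05}

\begin{abstract}
Let $\bU$ be a homogeneous space of a linear algebraic group over $\Q$, with no nonconstant units and with Zariski dense integral points. Suppose that the log anticanonical class of an equivariant compactification of $\bU$ is big. We prove that the number of integral points of log anticanonical height at most $T$ is asymptotic to $cT(\log T)^{b-1}$, as predicted by Manin's conjecture for integral points. Nothing is assumed about the stabilizer. The proof rests on a necessary and sufficient condition for the equidistribution of averaged translates of a homogeneous measure. An example shows that for other ample heights there may be no asymptotic formula at all.
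\end{abstract}
\maketitle

\section{Introduction.}

Translates of closed orbits have been used to count integral points for more than thirty years. Let $\Gamma$ be an arithmetic lattice in $G$, and let $\mu_H$ be the invariant probability measure on a closed orbit $H\Gamma/\Gamma$. Duke, Rudnick and Sarnak~\cite{DRS} showed that if the translates $g\mu_H$ equidistribute, then the number of points of $\Gamma H/H$ in a large ball is asymptotically proportional to its volume. They proved the equidistribution for symmetric subgroups, and Eskin and McMullen~\cite{EM} derived it from mixing. Eskin, Mozes and Shah~\cite{EMS} used Ratner's theorem to treat reductive $H$ under a non-focusing hypothesis, which excludes accumulation on orbits of intermediate subgroups. Some orbits of infinite volume were treated later, see~\cite{OS,SZ}.

Mohammadi and Salehi Golsefidy~\cite{MS} studied horospherical subgroups, for which focusing and escape of mass both occur. They found a cone, cut out by the fundamental weights, such that the translates equidistribute in its interior, focus on its walls and diverge outside it. For the anticanonical height on a flag variety, the count is then given by the volume of the part of the ball which lies over this cone.

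Arithmetic geometry predicts a uniform answer for the log anticanonical height. The analogue of Manin's conjecture~\cite{FMT} for integral points originates with Chambert-Loir and Tschinkel~\cite{CLT}. It was corrected by Wilsch~\cite{Wi} and formulated in general by Santens~\cite{Sa}. It is known for partial compactifications of vector groups~\cite{CLT2}, for certain two-sided compactifications of semisimple groups~\cite{TT}, and for toric varieties~\cite{Sa}. Zhang~\cite[\S1.2]{Zh2} asked for it on all homogeneous spaces. He proved the predicted asymptotic shape when $G$ and $H$ are connected and reductive, have no $\Q$-characters, and $H$ contains the identity component of its centralizer.\footnote{There is a further condition on the compact factors of $G$. When $H$ has $\Q$-characters, Zhang obtains a weighted count. See also~\cite{Zh1}.}

In this work we prove the asymptotic formula for all homogeneous spaces without nonconstant units, a condition which is part of the conjecture. The stabilizer may be trivial, non-reductive, disconnected or of infinite covolume, and there may be infinitely many intermediate subgroups. The reason is that the picture of~\cite{MS} is a general one. Every homogeneous measure has a polyhedral set of directions outside which its translates diverge, and after a small averaging they equidistribute in almost every direction of this set. We count on the open orbit only, so partial compactifications are not covered, and we obtain no error term.

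The dynamical input is Ratner's theorem~\cite{Ra}, linearization in Shah's form for polynomial maps~\cite{DM,Sh2,Sh3}, and quantitative non-divergence~\cite{KM}. Since the stabilizer may be small, we also need Schmidt's subspace theorem. Our use of it follows the slope formalism of Faltings and W\"ustholz~\cite{FW} and of Breuillard and de Saxc\'e~\cite{BdS}. Detecting focusing on a normal crossings boundary is an idea of Zhang~\cite{Zh2}. The main new step is the proof that focusing is confined to a set of directions of smaller dimension.

\section{Statement of the results}

We first fix notation. Except in the statement of Theorem~\ref{t:manin}, $\bG=\bM\ltimes\bR$ is a $\Q$-group in which $\bR$ is unipotent, $\bM$ is simply connected and semisimple, and no $\Q$-simple factor of $\bM$ is compact over $\R$. Let $\bH\ne\bG$ be a connected $\Q$-subgroup without nontrivial $\Q$-characters, possibly trivial. Let $G$ and $H$ be the groups of real points and $\Gamma\subset\bG(\Q)$ an arithmetic subgroup. The invariant probability measures on $G/\Gamma$ and $H\Gamma/\Gamma$ are $\mu_G$ and $\mu_H$.

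The variety $\bY=\bG/\bH$ is quasi-affine, and $Y=G/H$ is a component of $\bY(\R)$. Representations are algebraic and defined over $\Q$. If $V$ is one, its vectors and subspaces are rational unless we write $V_\R$, and $V_\Z$ is a $\Gamma$-stable lattice. For $y=gH$ and $w\in V_\R^H$, put $y\mu_H=g\mu_H$ and $yw=gw$.

Fix a smooth projective equivariant compactification $\overline\bY$ of $\bY$ whose boundary $\bE$ has simple normal crossings over $\overline\Q$. Let $E_\alpha$, $\alpha\in\mathcal A$, be the geometric components of $\bE$. We assume that $\bE$ is \emph{strict}: nonempty intersections of components are irreducible, and distinct Galois conjugate components are disjoint. This is achieved by blowing up all strata in order of increasing dimension.

Let $\overline Y$ be the closure of $Y$ in $\overline\bY(\R)$. We call $I\subseteq\mathcal A$ a \emph{face} if $Z_I=\overline Y\cap\bigcap_{\alpha\in I}E_\alpha$ is nonempty, and put
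\[
\Sigma=\bigcup_{I\text{ a face}}\R_{\ge0}^I\subset\R^{\mathcal A}.
\]
Choose continuous metrics on the bundles $\mathcal O(E_\alpha)$. For a large constant $C$, the functions $\max(0,-\log\|1_{E_\alpha}\|-C)$ define a proper map $\Log:Y\to\Sigma$. For $g\in G$ we have $\Log gy=\Log y+O_g(1)$.

Let $\xi\in\Sigma$ have support $I\neq\varnothing$. Take a point of $Z_I$ on no other component. Choose real local coordinates $(t,z)$ there, given by rational functions, such that $E_\alpha=\{t_\alpha=0\}$ and the orthant $\{t>0\}$ lies in $Y$. Let $Q$ be a compact cube in the variables $q=(s,z)$, where $s\in\R^I$ and $z$ is small. For large $\tau$, let $y_\tau(q)\in Y$ have coordinates $t_\alpha=e^{-\tau\xi_\alpha-s_\alpha}$ and $z$. We call $y_\tau:Q\to Y$ a \emph{box in the direction} $\xi$, and we study the measures
\[
\mu_\tau=\frac1{|Q|}\int_Qy_\tau(q)\mu_H\,dq .
\]

For a nonzero regular function $f$ on $\bY$, put
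\[
\phi_f(\xi)=\lim_{\tau\to\infty}\frac1\tau\log\sup_Q|f\circ y_\tau| .
\]
This is minus the monomial valuation of $f$ with weights $\xi$, so it does not depend on the box. For $w\in V_\R^H$, define $\phi_w$ in the same way from $\|yw\|$. Let
\[
\cC=\{\xi\in\Sigma:\ \phi_f(\xi)\ge0\text{ for all nonzero }f\in\Q[\bY]\}.
\]
If $W\subseteq V^H$ is a subspace, then $W_\R$ has a basis $e_i$ \emph{adapted} to $\xi$, meaning that $\phi_{\sum x_ie_i}(\xi)=\max_{x_i\ne0}\phi_{e_i}(\xi)$. Put $\deg_\xi W=\sum_i\phi_{e_i}(\xi)$. We say that $\xi$ is \emph{stable} if $\deg_\xi W>0$ for every $V$ and every subspace $W\subseteq V^H$ not contained in $V^G$.

\begin{thm}\label{t:trans}
With this notation the following hold.
\begin{itemize}
\item[i)] Finitely many of the inequalities $\phi_f\ge0$ define $\cC$. In particular $\cC$ is a finite union of rational polyhedral cones. If $\xi\notin\cC$, then $\mu_\tau$ diverges.
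\item[ii)] The measures $\mu_\tau$ converge to $\mu_G$ for every box in the direction $\xi$ if and only if $\xi$ is stable.
\item[iii)] Let $b=\dim\cC$. Then $b\ge1$. Almost every point of $\cC$, for the $b$-dimensional measure, is stable, and its support is a maximal face with $b$ elements.
\end{itemize}
\end{thm}

To put this in perspective, let $\bG$ be split and semisimple, and let $\bH$ be a maximal unipotent subgroup. Then $\Sigma$ can be identified with the Lie algebra of a maximal split torus. The $\phi_f$ are maxima of dominant weights, $\cC$ is the cone found in~\cite{MS}, and the stable points are its interior points. At the other extreme, if $\bH$ is trivial, each $y\mu_H$ is a point mass and all the equidistribution comes from the box.

\medskip
{\bf Integral points on homogeneous spaces:} let $\bX$ be a smooth projective variety and $\bD$ a divisor with simple normal crossings over $\overline\Q$. Put $\bU=\bX\setminus\bD$, and let $\mathcal U$ be a model of $\bU$ over $\Z$. Give $K_\bX+\bD$ a continuous metric at the real place and a model metric at the finite places. The \emph{log anticanonical height} is $\Ht(x)=\prod_v\|e\|_v$, where $e$ is a nonzero rational vector in the fibre of $K_\bX+\bD$ at $x$. Let
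\[
N(T)=\#\{x\in\mathcal U(\Z):\ \Ht(x)\le T\}.
\]

\begin{thm}\label{t:manin}
Suppose that a connected linear algebraic $\Q$-group acts on $\bX$ with open orbit $\bU$, and that $\dim\bU>0$. Suppose that $\overline\Q[\bU]^\times=\overline\Q^\times$, that $-(K_\bX+\bD)$ is big, and that $\mathcal U(\Z)$ is Zariski dense. Then there are $c>0$ and an integer $b\ge1$ such that
\[
N(T)\sim c\,T(\log T)^{b-1}\qquad\text{as }T\to\infty .
\]
\end{thm}

No thin set has to be removed, and number fields are included by restriction of scalars. The proof writes $N(T)$ as a finite linear combination of counting functions for spaces $\bU=\bG/\bH_0$, with $\bG$ as above and $\bH_0$ connected. For these spaces we identify $b$ and $c$.

Following~\cite{Wi,Sa}, call a set of components of $\bD$ \emph{obstructed} if some nonconstant $f\in\Q[\bU]$ has a pole along none of them. Let $r=\rk\Pic\bU$, and let $\bH$ be the common kernel of the $\Q$-characters of $\bH_0$. Then $\bY=\bG/\bH$ is a $\mathbb G_m^r$-torsor over $\bU$. In Section~\ref{s:manin} we construct a compactification $\overline\bY$ and an extension of $\Ht$ to $\bY(\A)$. We also construct a compact open set $B\subset\bY(\A_f)$ whose rational points lie $2^r$ to one over $\mathcal U(\Z)$. Let $m$ be the Tamagawa measure on $\bY(\A)$.

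\begin{thm}\label{t:constants}
In Theorem~\ref{t:manin}, let $\bU=\bG/\bH_0$ with $\bH_0$ connected.
\begin{itemize}
\item[i)] After a toroidal modification of $\bX$, which does not change $N(T)$, the divisor $\bD$ is strict and $b=\rk\Pic\bU+\max|I|$. Here $I$ runs over the unobstructed sets of components whose intersection meets the closure of a component of $\bU(\R)$ containing an integral point.
\item[ii)] We have
\[
N(T)\sim\frac{|\Pic\bH|}{2^r}\,m\{y\in\bG(\A)\bY(\Q):\ y_f\in B,\ \Log y_\infty\in\cC,\ \Ht(y)\le T\},
\]
where $\Log$ and $\cC$ refer to the component containing $y_\infty$.
\end{itemize}
\end{thm}

The exponent in (i) is the conjectured one for the modified pair. For semisimple $\bG$, the set $\bG(\A)\bY(\Q)$ is the Brauer--Manin set of $\bY$, and $\Pic\bH\simeq\Br\bY/\Br\Q$, see~\cite[\S\S2--3]{CTX}. So $c$ has Peyre's form, which is written out in~\eqref{e:c}. We have not compared its normalization term by term with that of~\cite{Sa}.

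Here is an example with trivial stabilizer. Let $\ell_1,\dots,\ell_k\in\overline\Q^2$ be a Galois stable set of pairwise independent vectors. Compactify $\SL_2$ by the quadric $\det g=w^2$, and blow up the lines $\{w=0,\ g\ell_j=0\}$. Theorem~\ref{t:manin} counts the matrices $\gamma\in\SL_2(\Z)$ with
\[
\|\gamma\|^{2-k}\prod_j\max(1,\|\gamma\ell_j\|)\le T .
\]
Their number is asymptotic to $cT\log T$ if some $\ell_j$ is real, and to $cT$ otherwise.

\medskip
{\bf Other heights:} Theorem~\ref{t:manin} is false for general ample heights, even for a norm on a closed orbit as in~\cite{DRS}.

\begin{prop}\label{p:example}
Let $\theta\in\R$ be a totally real algebraic number of degree at least two. There are a semisimple group $\bG$, a vector $v$ with closed orbit in a representation of $\bG$, and a norm, with the following properties. The function $n(T)=\#\{w\in\Gamma v:\|w\|\le T\}$ is $O(T^4)$, and it is not asymptotic to any continuous function. Moreover, $n(T)\gg T^4$ if and only if $\theta$ has bounded partial quotients.
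\end{prop}

\section{Preliminaries and notation}

\subsection{}
The group $\bG$ has no characters, has trivial Picard group and satisfies strong approximation. The group $G$ is connected and $\Gamma$ is a Zariski dense lattice, see~\cite{PR}. Our hypotheses on $\bG$ pass to its quotients by connected normal $\Q$-subgroups. Fix a faithful representation, so that we can speak of norms on $G$ and of polynomial maps into $G$. We regard $\mfr=\operatorname{Lie}(\bG/\bR)$ as a representation of $\bG$. We use three standard facts.

(G1) A nontrivial connected normal $\Q$-subgroup of a quotient of $\bG$ has nontrivial real unipotent elements. Indeed its radical is unipotent, and if the radical is trivial then the subgroup is isogenous to a product of $\Q$-simple factors of $\bM$. Unipotent elements lift along surjections, by the Jordan decomposition.

(G2) We have $G=G_c\,\pi(\R^N)$, where $G_c$ is the product of the compact factors of $\bM(\R)$ and $\pi:\R^N\to G$ is a polynomial map. Indeed, by the Cartan decomposition, each noncompact factor is a finite product of one-parameter unipotent subgroups, and so is $\bR(\R)$.

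(G3) Let $0<\vare<1$, and suppose that all nonzero vectors of $g\mfr_\Z$ have norm at least $\vare$. Then $g=g'\gamma$ with $\gamma\in\Gamma$ and $\|g'^{\pm1}\|\ll\vare^{-C}$, where $C$ depends only on $\bG$. To see this, move the image of $g$ in $\bM(\R)$ into one of finitely many Siegel sets. The simple roots of its torus part are bounded above, and they are $\gg\vare$ because there are rational root vectors. Finally, $\Gamma\cap\bR(\R)$ is cocompact in $\bR(\R)$.

\subsection{}\label{ss:val}
In coordinates $(t,z)$ at a point of $\overline Y$, a regular function has a convergent expansion $f=\sum_nf_n(z)t^n$ with exponents $n$ bounded below. On the cone attached to this point,
\[
\phi_f(\xi)=\max\{-\langle n,\xi\rangle:\ f_n\ne0\}.
\]
The right side is independent of the point and of the coordinates, see~\cite[\S3.1]{JM}. So $\phi_f$ is Lipschitz and piecewise linear with integer coefficients, and $\phi_{ff'}=\phi_f+\phi_{f'}$.

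The function $\phi_f$ is unchanged when $f$ is translated by $G$. Hence $\phi_f=\phi_w$, where $w$ is evaluation at the base point on the representation generated by $f$. Thus $\cC$ is also defined by the inequalities $\phi_w\ge0$, for nonzero rational $H$-fixed vectors $w$.

The subspaces $\{w\in V^H_\R:\phi_w(\xi)\le c\}$ are defined by membership in monomial ideals along a stratum. They are therefore defined over the real algebraic numbers, and we choose adapted bases with algebraic coordinates. If $\widetilde w$ spans the top exterior power of $W\subseteq V^H$, then
\begin{equation}\label{e:wedge}
\deg_\xi W\ge\phi_{\widetilde w}(\xi).
\end{equation}

By Dickson's lemma, $f$ is locally a finite sum of analytic multiples of monomials which occur in $f$. Since $\overline Y$ is compact, this gives
\begin{equation}\label{e:upper}
\log\|yw\|\le\phi_w(\Log y)+O_w(1)\qquad(y\in Y,\ w\in V_\R^H).
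\end{equation}
On a box, the leading terms of the expansion give
\begin{equation}\label{e:lead}
e^{-\tau\phi_w(\xi)}\,y_\tau(q)w=\Phi_w(q)+O(e^{-c\tau})
\end{equation}
for some $c>0$, uniformly on a complex neighbourhood of $Q$. Here $\Phi_w$ is holomorphic and nonzero. For an adapted basis the $\Phi_{e_i}$ are linearly independent. For vectors of equal weight this is the meaning of adaptedness, and different weights involve different exponentials $e^{-\langle n,s\rangle}$.

As $f$ varies in a finite dimensional space, only finitely many functions $\phi_f$ occur. Indeed, by Dickson's lemma again, all $f$ outside finitely many proper subspaces have the same Newton polyhedra, and one argues by induction on the dimension.

\subsection{}
Let $\mathcal F$ be a finite dimensional space of functions analytic near a compact rectangular box. Their orders of vanishing on the box are bounded by some $d$. By Taylor's formula,
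\begin{equation}\label{e:remez}
\sup_{Q'}|f|\gg\rho^d\|f\|\qquad(f\in\mathcal F)
\end{equation}
for every cube $Q'$ of side $\rho$ in the box.

We also use Hoffman's inequality: on a polyhedral cone, the distance to a subcone given by finitely many linear inequalities is at most a constant times the largest amount by which one of them fails.

\subsection{}
We recall three theorems. Polynomial maps below have degree at most $d$ and are defined on a cube $\Omega\subset\R^k$.

\begin{thma}[{\cite[Theorem 5.2]{KM}}]
There are $C,\beta>0$, depending on $d$, $k$ and $l$, with the following property. Let $p:\Omega\to\SL_l(\R)$ be polynomial and $0<\vare\le\rho\le1/l$. Suppose that $\sup_\Omega\|pw\|\ge\rho$ for all nonzero $w\in\bigwedge\Z^l$. Then the proportion of $x\in\Omega$ for which $p(x)\Z^l$ has a nonzero vector shorter than $\vare$ is at most $C(\vare/\rho)^\beta$.
\end{thma}

Let $u$ be a one-parameter unipotent subgroup of $G$. Consider the groups $L=\mathbf L(\R)^\circ$, with $\mathbf L$ a connected $\Q$-subgroup, such that $L\Gamma/\Gamma$ has finite volume and is ergodic under some one-parameter unipotent subgroup of $L$. There are countably many. Let $v_L\in\bigwedge\gfr$ be a rational vector representing $\operatorname{Lie}L$. Let $N^*(L)$ be the set of $g$ such that $g^{-1}ug$ lies in $L$ but in no smaller group of this family.

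\begin{thmb}
{\rm(1)} {\rm(\cite{Ra}, with \cite[Proposition 3.2]{Sh1})} A $u$-invariant probability measure on $G/\Gamma$ is carried by the union of the sets $N^*(L)\Gamma/\Gamma$. Almost every ergodic component carried by $N^*(L)\Gamma/\Gamma$ is $g\mu_L$ for some $g\in N^*(L)$.

{\rm(2)} {\rm(\cite{DM}, \cite[Theorem 4.1]{Sh3})} Given $d$, $k$, $\vare>0$ and a compact set in $N^*(L)\Gamma/\Gamma$, there are an open neighbourhood $\mathcal O$ of this set and a constant $C$ with the following property. For each polynomial $p:\Omega\to G$, either $\sup_\Omega\|p\gamma v_L\|\le C$ for some $\gamma\in\Gamma$, or the proportion of $x\in\Omega$ with $p(x)\Gamma\in\mathcal O$ is less than $\vare$.
\end{thmb}

\begin{thmc}[Schmidt~\cite{Sch}]
Let $x_1,\dots,x_k$ be independent linear forms in $k\ge2$ variables with algebraic coefficients, and let $\vare>0$. The nonzero $w\in\Z^k$ with $\prod_i|x_i(w)|\le\|w\|^{-\vare}$ lie in finitely many proper rational subspaces.
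\end{thmc}

\section{Translates of homogeneous measures}

This section proves Theorem~\ref{t:trans}. We first show that integral vectors grow on very small pieces of a box. On such pieces the box is close to a polynomial map, so that Theorems A and B apply.

\subsection{}
Fix a box in a direction $\xi\ne0$. A \emph{$\delta$-cube} is a cube of side $e^{-\delta\tau}$.

\begin{lem}\label{l:fixed}
Let $S$ be a set of nonzero vectors in $V_\Z\cap V^H$. Suppose that $\deg_\xi W\ge\kappa\dim W$ for every subspace $W\subseteq V^H$ which meets $S$. Then for every $\vare>0$, every sufficiently small $\delta>0$ and all large $\tau$,
\[
\sup_{Q'}\|y_\tau w\|\ge e^{(\kappa-\vare)\tau}
\]
for all $w\in S$ and all $\delta$-cubes $Q'\subset Q$.
\end{lem}

\begin{proof}
Let $e_i$ be an adapted basis of $V_\R^H$, with weights $c_i=\phi_{e_i}(\xi)$ and coordinates $x_i$. Put $|w|_\tau=\max_i|x_i(w)|e^{c_i\tau}$. By~\eqref{e:lead} and~\eqref{e:remez}, the supremum is $\gg e^{-d\delta\tau}|w|_\tau$ as soon as $d\delta<c$. It is therefore enough to show, for each $\vare>0$, that $|w|_\tau\ge e^{(\kappa-\vare)\tau}$ on $S$ for large $\tau$.

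Suppose that this fails for $w_n\in S$ and $\tau_n\to\infty$. Let $W$ be a subspace of least dimension $k$ containing $w_n$ for infinitely many $n$, and keep only these $n$. Go through the forms $x_i$ in order of decreasing weight, retaining each one which is independent on $W$ of those already retained. This gives $k$ forms whose weights add up to $\deg_\xi W$. The product of their absolute values at $w_n$ is at most $e^{-k\vare\tau_n}$, while $\|w_n\|\le e^{O(\tau_n)}$. For $k=1$ this is absurd. For $k\ge2$, Theorem C contradicts the minimality of $W$.
\end{proof}

For a given $V$ the degrees take finitely many values. So if $\xi$ is stable, the lemma applies with some $\kappa>0$ to the set of all $H$-fixed integral vectors which are not $G$-invariant.

\subsection{}
To deal with vectors which are not fixed by $H$, we lift the box to $G$. Let $\sigma:Y\to G$ be a semialgebraic section which minimizes $\|g\|+\|g^{-1}\|$ in each fibre. It is locally bounded, so $\|\sigma(y_\tau(q))^{\pm1}\|\le e^{O(\tau)}$ by the \L{}ojasiewicz inequality. We refer to~\cite{BCR} for facts on semialgebraic sets.

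Let $X_1,\dots,X_l$ be nilpotent elements of $\hfr_\R$, with algebraic coordinates, whose span contains every nilpotent element of $\hfr_\R$. Put $u(x)=\prod_j\exp(x_jX_j)$. Let $\eta(q')=h_0\exp(q')$, where $h_0\in H$ and $q'$ runs over a small cube $Q_H\subset\hfr_\R$. For a constant $K>0$, define
\[
\Theta_\tau(q,x,q')=\sigma(y_\tau(q))\,u(e^{K\tau}x)\,\eta(q')
\qquad\text{on }\widetilde Q=Q\times[0,1]^l\times Q_H .
\]

\begin{lem}\label{l:all}
Fix a representation $V$, and let $K$ be large enough.
\begin{enumerate}
\item If $\xi$ is stable, there are $\kappa,\delta>0$ such that, for large $\tau$, we have $\sup_\Omega\|\Theta_\tau w\|\ge e^{\kappa\tau}$ for all $w\in V_\Z\setminus V^G$ and all $\delta$-cubes $\Omega\subset\widetilde Q$.
\item Suppose that $\phi_{w'}(\xi)\ge0$ for all nonzero $H$-fixed $w'\in\bigwedge(\bigwedge V)$. For each $\vare>0$ there is $\delta>0$ such that, for large $\tau$, we have $\sup_\Omega\|\Theta_\tau w\|\ge e^{-\vare\tau}$ for all nonzero $w\in V_\Z$ and all $\delta$-cubes $\Omega\subset\widetilde Q$.
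\end{enumerate}
\end{lem}

\begin{proof}
Choose finitely many $h_i\in\bH(\Q)$, including the identity, which span the algebra generated by $\bH(\Q)$ in $\End V$. This algebra contains the image of $\hfr$.

For fixed $g$, the coordinates of $gu(e^{K\tau}x)\eta(q')w$ are polynomials of bounded degree in $x$, whose coefficients are matrix coefficients of $\bH$ on $V$. They lie in a fixed finite dimensional space. As $\eta(Q_H)$ is Zariski dense in $\bH$, taking the constant term or the coefficient of $x_j$ and evaluating it at $h_i$ is a linear form on that space. Put $R=e^{d\delta\tau}\sup_\Omega\|\Theta_\tau w\|$, with $d$ as in~\eqref{e:remez}, and let $Q'$ be the projection of $\Omega$ to $Q$. We obtain
\begin{equation}\label{e:small}
\|\sigma(y)h_iw\|\ll R,\qquad\|\sigma(y)X_jh_iw\|\ll e^{-K\tau}R\qquad(y\in y_\tau(Q')).
\end{equation}

Let $W$ be the span of the $h_iw$, and choose a basis $w_1,\dots,w_k$ among them. The vector $\widetilde w=w_1\wedge\dots\wedge w_k$ has bounded denominators. It is fixed by $H$, since $\bH$ has no $\Q$-characters, and $\|y\widetilde w\|\ll R^k$ on $y_\tau(Q')$. Part (2) now follows from~\eqref{e:wedge} and Lemma~\ref{l:fixed}, applied to $\bigwedge^kV$ with $\kappa=0$.

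For (1), suppose that $\sup_\Omega\|\Theta_\tau w\|<e^{\kappa\tau}$. Apply Lemma~\ref{l:fixed} to the finitely many representations which occur below. If $\kappa$ and $\delta$ are small enough, we obtain the following principle:
\begin{itemize}
\item[$(*)$] an $H$-fixed vector $w'$ with bounded denominators is $G$-invariant if $\|yw'\|\ll\max(1,R)^{(\dim V)^3}$ on $y_\tau(Q')$.
\end{itemize}
In particular $\widetilde w$ is invariant, and $W$ is $G$-stable.

We may assume that $R\le e^\tau$. Then~\eqref{e:small} gives $\|h_iw\|\le e^{C\tau}$ and $\|X_jh_iw\|\le e^{(C-K)\tau}$, with $C$ independent of $K$. For large $K$, Liouville's inequality forces $X_jh_iw=0$. So every nilpotent element of $\hfr_\R$ acts trivially on $W$.

The invariant vector $\widetilde w$ gives a $G$-isomorphism $\End W\simeq W\otimes\bigwedge^{k-1}W$. It sends the restriction of $X\in\hfr$ to
\[
\widehat X=\sum_i(-1)^{i-1}Xw_i\otimes(w_1\wedge\dots\wedge w_{i-1}\wedge w_{i+1}\wedge\dots\wedge w_k).
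\]
Let $X$ run over a fixed basis of $\hfr$. Each $Xw_i$ is one of finitely many fixed rational combinations of the $h_jw$. So the vectors $\widehat X\in V\otimes\bigwedge^{k-1}V$ have bounded denominators, and $\|\sigma(y)\widehat X\|\ll R^k$. Their span is $H$-stable. Applying $(*)$ to the exterior product of a basis chosen among them, we see that it is $G$-stable.

Thus the image of $\bH$ in $\mathrm{GL}(W)$ is normal in the image of $\bG$. It has no nontrivial real unipotent elements, so it is trivial by (G1). Hence $w$ is fixed by $H$, and $(*)$ shows that $w\in V^G$.
\end{proof}

\begin{lem}\label{l:poly}
Given $\vare,\delta,K>0$, there is $d$ such that the following holds for large $\tau$. All but a proportion $\vare$ of $\widetilde Q$ is covered by $\delta$-cubes $\Omega\subset\widetilde Q$ with disjoint interiors. On each of them there is a polynomial map $p:\Omega\to G$ of degree at most $d$ with $\|\Theta_\tau p^{-1}-1\|<\vare$.
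\end{lem}

\begin{proof}
By (G2) we can write $\sigma(y)u(x)h=k\,\pi(S)$, where
\[
(k,S):Y\times\R^l\times H\to G_c\times\R^N
\]
is semialgebraic. There is a nonzero real regular function $F$ on the irreducible quasi-affine variety $\bY\times\mathbb G_a^l\times\bH$ with two properties. First, on each connected component of $\{F\neq0\}$, the map $S$ is analytic and $\|kk'^{-1}-1\|<\vare/2$ for any two values $k,k'$. Second, each coordinate of $S$ is a root of a polynomial with regular coefficients whose leading coefficient and discriminant divide $F$.

Substitute $(y_\tau(q),e^{K\tau}x,\eta(q'))$ into a nonzero regular function. As in~\eqref{e:lead}, the result is $e^{c\tau}(f_0+o(1))$ on a complex neighbourhood of $\widetilde Q$, for some $c\in\R$ and some nonzero holomorphic $f_0$. So all but a proportion $\vare/2$ of $\widetilde Q$ is covered by finitely many fixed cubes with convex complex neighbourhoods on which $|F|\ge e^{-C\tau}$. On these neighbourhoods the roots are simple. Hence $S$ extends holomorphically, and it is bounded by $e^{O(\tau)}$.

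Subdivide into $\delta$-cubes. On each one, let $P$ be the Taylor polynomial of $S$ of degree $d'$ at the centre. By Cauchy's estimate,
\[
\|\pi(S)\pi(P)^{-1}-1\|\ll_{d'}e^{C'\tau-(d'+1)\delta\tau},
\]
with $C'$ independent of $d'$. Take $d'$ large and $p=k_0\pi(P)$, where $k_0$ is the value of $k$ at the centre.
\end{proof}

\subsection{}
Let $V_*$ be the direct sum of $\bigwedge\gfr$ and the space of affine functions on the vector group $\bG/[\bG,\bG]$. The next proposition is a version of the argument of~\cite{Sh2} for sequences of maps.

\begin{prop}\label{p:poly}
Let $p_n:[0,1]^k\to G$ be polynomial maps of bounded degree. Suppose that
\[
R_n=\inf\{\,\sup\|p_nw\|:\ w\in V_{*,\Z}\setminus V_*^G\}\longrightarrow\infty .
\]
Then the images of Lebesgue measure in $G/\Gamma$ converge to $\mu_G$.
\end{prop}

\begin{proof}
We use induction on $\dim\bG$, the trivial group being clear. If $\bN$ is a connected normal $\Q$-subgroup, exterior multiplication by the invariant vector $v_N$ embeds $\bigwedge(\gfr/\mathfrak n)$ in $\bigwedge\gfr$. Hence the hypothesis passes to $\bG/\bN$. Taking $\bN=\bR$ gives $\sup\|p_nw\|\gg1$ for all nonzero $w\in\bigwedge\mfr_\Z$. By Theorem A and (G3), no mass escapes.

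The maps $\Lambda_{n,j}=(\partial_jp_n)p_n^{-1}$ are polynomials of bounded degree. Let $M_n$ be the largest of their sup norms. Since no mass escapes, there are $\gamma_n\in\Gamma$ such that some value of $p_n\gamma_n^{-1}$ lies in a fixed compact set. If $M_n$ were bounded along a subsequence, $p_n\gamma_n^{-1}w$ would be bounded on the whole cube for each fixed $w$. This contradicts the hypothesis, since $G$ acts nontrivially on $V_*$. So $M_n\to\infty$. Along a subsequence, $\Lambda_{n,j}/M_n$ converges for some $j$ to a nonzero polynomial $\Lambda$.

Suppose that the conclusion fails. We may assume that, for some $\varphi\in C_c(G/\Gamma)$ and $\vare>0$, the average of $\varphi(p_n\Gamma)$ differs from $\mu_G(\varphi)$ by at least $\vare$ for all $n$. Divide the cube into cubes of side $r_n$. Let $r_n\to0$ so slowly that $r_nM_n\to\infty$ and that, by~\eqref{e:remez}, the hypothesis holds uniformly on the small cubes. The zero set of $\Lambda$ is null. So, along a subsequence, we can choose small cubes $\Omega_n$ on which the difference is at least $\vare/2$, and which converge to a point $x_0$ with $\Lambda(x_0)\ne0$. We may assume that the images of the normalized Lebesgue measures on $\Omega_n$ converge to a probability measure $\mu$. Then $\mu\ne\mu_G$.

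Let $\mathbf e_j$ be the $j$-th coordinate vector. For fixed $a\in\R$, the differential equation for $p_n$ gives
\[
p_n(x+a\mathbf e_j/M_n)\,p_n(x)^{-1}\longrightarrow u(a):=\exp(a\Lambda(x_0))
\]
uniformly for $x\in\Omega_n$. The limit is polynomial in $a$, so $u$ is unipotent. Since $r_nM_n\to\infty$, the measure $\mu$ is $u$-invariant.

Suppose that $\mu$ gives positive mass to $N^*(L)\Gamma/\Gamma$. By Theorem B(2), there are $\gamma_n\in\Gamma$ such that $p_n\gamma_nv_L$ is bounded on $\Omega_n$. The hypothesis forces $v_L$ to be invariant. So $\mathbf L$ is normal, and it contains the smallest normal $\Q$-subgroup $\bN$ containing $u$. By Theorem B(1), $\mu$ is invariant under the connected group $\bN(\R)$. By induction, its image in $G/\bN(\R)\Gamma$ is the Haar measure. Hence $\mu=\mu_G$, a contradiction.
\end{proof}

\subsection{}
We can now prove the first two parts of the theorem.

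\begin{proof}[Proof of Theorem~\ref{t:trans}(i)]
Suppose that $\xi\ne0$ satisfies $\phi_w(\xi)\ge0$ for the nonzero $H$-fixed vectors of the single representation $\bigwedge\bigwedge\bigwedge\mfr$. By \S\ref{ss:val}, these are finitely many conditions. We show that $\xi\in\cC$.

Let $\vare>0$. Apply Lemma~\ref{l:all}(2) to $\bigwedge\mfr$, then Lemma~\ref{l:poly}, then Theorem A. For each large $\tau$ we find a value $g$ of $\Theta_\tau$ such that all nonzero vectors of $g\mfr_\Z$ have norm $\gg_\vare e^{-\vare\tau}$. By (G3), $g=g'\gamma$ with $\|g'^{\pm1}\|\ll_\vare e^{C\vare\tau}$. Let $w$ be a nonzero rational $H$-fixed vector in any representation. The norms of the vectors in $\Gamma w$ are bounded below, so $\|gw\|\gg_\vare e^{-C_w\vare\tau}$. Since $gH\in y_\tau(Q)$, we get $\phi_w(\xi)\ge-C_w\vare$. Letting $\vare\to0$ shows that $\xi\in\cC$.

Fix from now on rational $H$-fixed vectors $w_1,\dots,w_k$ such that $\cC=\{\phi_{w_i}\ge0\}$. Apply Hoffman's inequality on cones where all the $\phi_{w_i}$ are linear. This gives
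\begin{equation}\label{e:hoffman}
\dist(\xi',\cC)\ll\max_i\max(0,-\phi_{w_i}(\xi'))\qquad(\xi'\in\Sigma).
\end{equation}
If $yH\Gamma/\Gamma$ meets a fixed compact set, then $\|yw_i\|\gg1$ for every $i$. By~\eqref{e:upper} and~\eqref{e:hoffman}, such a point $y$ satisfies
\begin{equation}\label{e:support}
\dist(\Log y,\cC)\ll1 .
\end{equation}
In particular, $\mu_\tau$ diverges when $\xi\notin\cC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:trans}(ii)]
Let $\xi$ be stable. The measure $\mu_H$ is invariant under each $u(x)$. It is also a limit, in total variation, of convex combinations of images of normalized Lebesgue measures under maps $\eta$. So it suffices to show that $\Theta_\tau\Gamma$ equidistributes for each $\eta$.

Choose $K$, $\kappa$ and $\delta$ by Lemma~\ref{l:all}(1) for $V_*$, and apply Lemma~\ref{l:poly} with a small $\vare$. Any sequence of the resulting polynomials, with $\tau\to\infty$, satisfies the hypothesis of Proposition~\ref{p:poly} after rescaling. So they equidistribute uniformly. Now sum over the cubes and let $\vare\to0$.

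Conversely, suppose that $\deg_\xi W\le0$ for some $W\subseteq V^H$ not contained in $V^G$. Let $w$ span the top exterior power of $W$, and fix $q_0\in Q$.

Assume first that $w$ is not invariant. By~\eqref{e:wedge} and~\eqref{e:lead}, $y_\tau w$ converges uniformly to a continuous map $\Phi$. Consider the set of $g\Gamma$ such that $g\Gamma w$ meets the closed $\vare$-ball about $\Phi(q_0)$. These closed sets decrease to a null set as $\vare\to0$, so one of them is proper. It supports $\mu_\tau$ for a small cube about $q_0$ and large $\tau$.

Assume next that $w$ is invariant. Then $W$ is a nontrivial subrepresentation on which $H$ acts trivially, and $\deg_\xi W=0$. Define $a_\tau\in\SL(W_\R)$ by
\begin{equation}\label{e:a}
a_\tau e_i=e^{-\tau\phi_{e_i}(\xi)}e_i
\end{equation}
for an adapted basis. By~\eqref{e:lead}, $y_\tau(q)a_\tau$ converges uniformly in $\SL(W_\R)$. So $y_\tau(q)y_\tau(q_0)^{-1}$ is close to the identity on $W_\R$ when $q$ is close to $q_0$. For a small cube, the image of $\mu_\tau$ in the corresponding quotient of $G/\Gamma$ then has support of small diameter.

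In both cases some box fails to equidistribute.
\end{proof}

\subsection{}
We turn to part (iii). The idea is as follows. If a nonconstant function stayed bounded on an open piece of $\cC$, then translating by $\Gamma$ would produce directions of $\cC$ transversal to that piece.

\begin{lem}\label{l:return}
Let $\xi\in\cC$ be nonzero, and let $v$ be a rational $H$-fixed vector with $\phi_v(\xi)=0$. There are points $y'_\tau\in Y$ with $\Log y'_\tau=\tau\xi+O(1)$ and $y'_\tau v\to v$.
\end{lem}

\begin{proof}
Choose a rational polynomial $P$ which vanishes on $\overline{\bG v}\setminus\bG v$ but not at $v$. Put $f(y)=P(yv)$. On a box, $y_\tau v$ converges by~\eqref{e:lead}. Since $\phi_f(\xi)\ge0$, there is $q$ such that its limit $v'$ at $q$ satisfies $P(v')\ne0$. Thus $v'$ is a real point of the orbit $\bG v$. The $G$-orbits in $(\bG v)(\R)$ are open and closed, so $v'=gv$ for some $g\in G$. Take $y'_\tau=g^{-1}y_\tau(q)$.
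\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:trans}(iii)]
The set $\Gamma H/H$ is infinite and discrete, and its points satisfy~\eqref{e:support}. Since $\Log$ is proper, $b\ge1$.

There are only countably many functions $\phi_w$ with $w$ rational. So almost every $\xi\in\cC$ has the following property: near $\xi$, the set $\cC$ coincides with a $b$-dimensional linear subspace, and each $\phi_w$ is linear on some neighbourhood of $\xi$ in this subspace. Fix such a $\xi$, with support $I$.

\emph{Step 1: $\phi_w(\xi)>0$ for every non-invariant rational $H$-fixed vector $w$.}
Suppose that $\phi_w(\xi)=0$. Being linear and nonnegative, $\phi_w$ vanishes on $\cC$ near $\xi$. Let $v$ be the direct sum of $w$ and of those $w_i$ for which $\phi_{w_i}(\xi)=0$. Take $y'_\tau$ from Lemma~\ref{l:return}.

Fix $\gamma\in\Gamma$, and put $\xi_\tau=\Log(\gamma y'_\tau)=\tau\xi+O_\gamma(1)$. The constants $C_1,C_2,C_3$ below do not depend on $\gamma$, provided $\tau$ is large in terms of $\gamma$.

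If $\phi_{w_i}(\xi)>0$, then $\phi_{w_i}(\xi_\tau)>0$. Otherwise $\gamma y'_\tau w_i\to\gamma w_i$, whose norm is bounded below independently of $\gamma$, and~\eqref{e:upper} gives $\phi_{w_i}(\xi_\tau)\ge-C_1$. By~\eqref{e:hoffman}, $\xi_\tau$ is within $C_2$ of a point of $\cC$. The direction of this point tends to that of $\xi$, so $\phi_w$ vanishes there. Now the Lipschitz property and~\eqref{e:upper} give $\|\gamma y'_\tau w\|\le C_3$.

Letting $\tau\to\infty$, we get $\|\gamma w\|\le C_3$ for all $\gamma\in\Gamma$. So $\Gamma w$ is finite, and $w$ is invariant by Zariski density.

\emph{Step 2: $I$ is a maximal face and $|I|=b$.}
Each inequality $\phi_{w_i}\ge0$ either holds identically or, by Step 1, is strict at $\xi$. So $\cC$ contains a neighbourhood of $\xi$ in $\Sigma$. Thus $\Sigma$ coincides near $\xi$ with a $b$-dimensional linear space, which proves the claim.

\emph{Step 3: $\xi$ is stable.}
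Suppose that $\deg_\xi W\le0$ with $W\subseteq V^H$ and $W\not\subseteq V^G$. By~\eqref{e:wedge} and Step 1, $W$ is a subrepresentation and $\deg_\xi W=0$. By (G1), some one-parameter unipotent subgroup $u$ of $G$ acts nontrivially on $W_\R$.

The set $Z_I$ is compact and $G$-invariant. For $p_0\in Z_I$, the limit $p=\lim_{x\to\infty}u(x)p_0$ exists, lies in $Z_I$ and is fixed by $u$. Since $I$ is maximal, $p$ lies on no other boundary component. Choose $y'_\tau\in Y$ tending to $p$ with $\Log y'_\tau=\tau\xi+O(1)$. The unipotent group $u$ acts trivially on the normal line to each $E_\alpha$ at $p$. Hence
\[
\Log u(x)y'_\tau-\Log y'_\tau\longrightarrow0\qquad\text{for each fixed }x .
\]
Let $a_\tau$ be as in~\eqref{e:a}. By~\eqref{e:upper}, both $y'_\tau a_\tau$ and $u(x)y'_\tau a_\tau$ are bounded in $\SL(W_\R)$ for large $\tau$, by a constant independent of $x$. So $u$ is bounded on $W_\R$, a contradiction.
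\end{proof}

\section{Counting points in an orbit.}

Let $\omega$ be a nonzero invariant form of top degree on $\bY$, defined over $\Q$. Write
\[
\operatorname{div}\omega=-\sum_\alpha(A_\alpha+1)E_\alpha,\qquad A(\xi)=\sum_\alpha A_\alpha\xi_\alpha .
\]
Fix a continuous metric on $K_{\overline\bY}+\bE$ at the real place, and put $\hh(y)=\|\omega(y)\|$. In coordinates $(t,z)$ we have
\begin{equation}\label{e:local}
|\omega|=|t|^{-A}\varrho\,\Bigl|\frac{dt}t\,dz\Bigr|,\qquad\hh=|t|^{-A}\varrho\,\Bigl\|\frac{dt}t\wedge dz\Bigr\|,
\end{equation}
where $|t|^{-A}=\prod|t_\alpha|^{-A_\alpha}$ and $\varrho$ is continuous and positive.

Assume that $A>0$ on $\cC\setminus\{0\}$. For a maximal face $I$ with $|I|=b$, put $\cC_I=\cC\cap\R^I$ and
\[
a_I=\frac1{(b-1)!}\int_{\cC_I}e^{-A(\xi)}\,d\xi,\qquad
m_I=\int_{Z_I}\Bigl\|\frac{dt}t\wedge dz\Bigr\|^{-1}|dz| .
\]
In $m_I$, each point is counted once for every adjacent orthant contained in $Y$. The integrand is the residue measure of~\cite{CLT}. Let $c(Y)=\sum_Ia_Im_I$. It is finite, and it is positive by Theorem~\ref{t:trans}(iii).

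\begin{prop}\label{p:count}
Give $G$ and $H$ Haar measures compatible with $|\omega|$. Under the above assumption,
\[
v(T):=\int_{\hh(y)\le T,\ \Log y\in\cC}|\omega|\ \sim\ c(Y)\,T(\log T)^{b-1},
\]
and
\[
\#\{y\in\Gamma H/H:\ \hh(y)\le T\}\sim\frac{\vol(H/H\cap\Gamma)}{\vol(G/\Gamma)}\,v(T).
\]
\end{prop}

\begin{proof}
We treat two functions $\Psi$ on $Y$ together. The first is the characteristic function of $\Log^{-1}(\cC)$, and for it we put $\Psi_\infty=1$. The second is $\Psi(y)=(y\mu_H)(\varphi)$ with $\varphi\in C_c(G/\Gamma)$, and for it we put $\Psi_\infty=\mu_G(\varphi)$. Both are bounded. By~\eqref{e:support}, both are supported where $\Log y$ is within a bounded distance of $\cC$. We claim that
\begin{equation}\label{e:claim}
\int_{\hh\le T}\Psi\,|\omega|=(\Psi_\infty c(Y)+o(1))\,T(\log T)^{b-1}.
\end{equation}

By~\eqref{e:local}, the part of $Y$ over a unit ball about $\xi$ has volume $O(e^{A(\xi)})$, and $\hh\asymp e^{A(\xi)}$ there. So a bounded neighbourhood of a $k$-dimensional polyhedral subcone of $\cC$ contributes $O(T(\log T)^{k-1})$ if $k\ge1$, and $O(1)$ if $k=0$. By Theorem~\ref{t:trans}(iii), we may therefore keep only those $y$ for which $\Log y$ is near some $\cC_I$ and has all its $I$-coordinates large. Such points are close to the compact set $Z_I$.

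Cover $Z_I$ by finitely many charts, take a partition of unity, and consider one function $\chi$ of the partition and one orthant. Put $t_\alpha=e^{-\xi_\alpha}$ and $\beta=\varrho\|\frac{dt}t\wedge dz\|$. The contribution is
\[
\int\chi\varrho\,e^{A(\xi)}\,\mathbf 1[e^{A(\xi)}\beta\le T]\,\Psi\,d\xi\,dz .
\]
Substitute $\xi=\tau\theta+s$, where $A(\theta)=1$ and $\tau=\log T-\lambda$, and average over $s\in[0,1]^I$. Let $d\theta$ be the measure on $\{A=1\}$ with $d\xi=\tau^{b-1}d\tau\,d\theta$. It gives mass $a_I$ to the slice of $\cC_I$. After discarding a bounded set of $\xi$, the variable $\theta$ is bounded, $\tau$ is positive and $\lambda$ is bounded below. The contribution, divided by $T(\log T)^{b-1}$, becomes
\[
\iint\Bigl(\frac\tau{\log T}\Bigr)^{b-1}e^{-\lambda}
\Bigl(\int\chi\varrho\,e^{A(s)}\,\mathbf 1[e^{A(s)}\beta\le e^\lambda]\,\Psi\,ds\,dz\Bigr)d\lambda\,d\theta+o(1).
\]

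For fixed $\lambda$ and $\theta\notin\cC_I$, the inner integral vanishes for large $T$. Almost every $\theta\in\cC_I$ is stable and interior to $\cC_I$. For such $\theta$, the average of $\Psi$ over any box in the direction $\theta$ tends to $\Psi_\infty$, by Theorem~\ref{t:trans}(ii). For almost every $\lambda$, the weight multiplying $\Psi$ converges in $L^1$ to its value at $t=0$, and this value is Riemann integrable. So in the limit we may replace $\Psi$ by $\Psi_\infty$ and set $t=0$. By dominated convergence and integration in $\lambda$, the limit is
\[
\Psi_\infty\,a_I\int(\chi\varrho\beta^{-1})(0,z)\,dz .
\]
Summing over charts, orthants and faces gives~\eqref{e:claim}, and with it the first assertion.

For the second we argue as in~\cite{DRS}. Put $F_T(g\Gamma)=\#\{y\in\Gamma H/H:\hh(gy)\le T\}$. Unfolding gives
\[
\int_{G/\Gamma}F_T\,\varphi\,d\mu_G=\frac{\vol(H/H\cap\Gamma)}{\vol(G/\Gamma)}\int_{\hh\le T}(y\mu_H)(\varphi)\,|\omega| .
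\]
Since $\overline Y$ is compact, $\hh(gy)/\hh(y)\to1$ uniformly in $y$ as $g\to e$. So, given $\vare>0$, we have
\[
F_{T/(1+\vare)}(g\Gamma)\le F_T(\Gamma)\le F_{(1+\vare)T}(g\Gamma)
\]
for $g$ near $e$. Take $\varphi\ge0$ of integral one supported near the identity coset, apply~\eqref{e:claim}, and let $\vare\to0$.
\end{proof}

\section{Manin's conjecture for integral points.}\label{s:manin}

We now prove Theorems~\ref{t:manin} and~\ref{t:constants}. We allow $\mathcal U(\Z)$ to be the set of rational points in any compact open subset $B_0$ of $\bU(\A_f)$.

\subsection{}
We first reduce to $\bU=\bG/\bH_0$ with $\bH_0$ connected.

The quotient of $\bU$ by the common kernel of the geometric characters of the given group is a torus. It is trivial because $\bU$ has no nonconstant units. So we may assume that the group has a semisimple Levi factor and, after passing to a cover, that this factor is simply connected.

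Let $\bG$ be the normal subgroup generated by the unipotent radical and the $\Q$-simple factors which are noncompact over $\R$. Then $\bG\backslash\bU$ is a homogeneous space of a group with compact real points. It is therefore affine with compact real locus, and $\mathcal U(\Z)$ has finite image in it. By Zariski density it is a point. Thus $\bU=\bG/\bH_0$, with $\bG$ as in Section~2.

The cover $\bG/\bH_0^\circ\to\bU$ is a torsor under a finite group. By the Chevalley--Weil theorem there are finitely many twists $\bU_j\to\bU$ of this torsor such that each integral point lifts to exactly one of them. The number of its lifts depends only on $j$. Each $\bU_j$ is a homogeneous space of $\bG$ with connected stabilizers, and the preimage of $B_0$ in $\bU_j(\A_f)$ is compact and open.

By Abhyankar's lemma, the normalization of $\bX$ in $\bU_j$ is toroidal. It can be resolved by blowing up a monomial ideal~\cite{Ni}, and we may make the boundary strict. These operations are equivariant because $\bG$ is connected. The log canonical bundle of the resulting pair is the pullback of $K_\bX+\bD$. So bigness and the height are preserved, and it is enough to treat each $\bU_j$ which has an integral point.

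\subsection{}
Assume from now on that $\bH_0$ is connected and $\bD$ is strict. The group $\Pic\bU$ is the group of $\Q$-characters of $\bH_0$, and their common kernel $\bH$ is connected and has no $\Q$-characters. Choose line bundles $M_1,\dots,M_r$ on $\bX$ which restrict to a basis of $\Pic\bU$. Every line bundle on $\bX$ has a unique $\bG$-linearization.

The variety $\bY=\bG/\bH$ is the fibre product over $\bU$ of the complements of the zero sections in the $M_j^{-1}$. Compactify it by the fibre product over $\bX$ of the bundles $\mathbb P(\mathcal O\oplus M_j^{-1})$. Then blow up strata to make the boundary strict. This gives $\overline\bY$, and $K_{\overline\bY}+\bE$ is the pullback of $K_\bX+\bD$. Hence
\[
\Ht(y)=\prod_v\|\omega(y_v)\|_v=\hh(y_\infty)\,\Ht_f(y_f)
\]
is a function on $\bY(\A)$ which induces the given height on rational points.

Choose integral models of the $M_j$. Let $B$ consist of the points of $\bY(\A_f)$ above $B_0$ whose $r$ fibre coordinates have norm one at every prime. Then $B$ is compact and open, and each integral point of $\bU$ has exactly $2^r$ rational lifts in $B$.

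\begin{lem}\label{l:big}
For each component $Y$ of $\bY(\R)$ containing a rational point, $A>0$ on $\cC\setminus\{0\}$.
\end{lem}

\begin{proof}
Let $M$ be a metrized line bundle on $\bX$. The pullback of $M^{-1}$ to $\bY$ has an invariant trivializing section. Its norm $\hh_M$ satisfies $\log\hh_M(y)=l_M(\Log y)+O(1)$, for a linear form $l_M$ which is additive in $M$. For $L=-(K_\bX+\bD)$ we have $l_L=A$.

A nonzero section of $M$ over $\Q$ gives a nonzero $f\in\Q[\bY]$ with $|f|\ll\hh_M$. In that case $l_M\ge\phi_f\ge0$ on $\cC$. Since $L$ is big, for every $M$ there is $n>0$ such that both $nL+M$ and $nL-M$ have nonzero sections. Therefore $|l_M|\le nA$ on $\cC$.

Suppose that $\xi\in\cC$ and $A(\xi)\le0$. Then $l_M(\xi)=0$ for all $M$. But $|\log\hh_{\mathcal O(\bD)}|+\sum_j|\log\hh_{M_j}|$ is a proper function on $Y$. So $\xi=0$.
\end{proof}

\subsection{}
It remains to sum over the orbits. This is the computation of Borovoi and Rudnick~\cite[\S\S4--5]{BR}, which we recall.

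Let $\widehat H=\Pic\bY_{\overline\Q}$ be the geometric character module of $\bH$. The Tamagawa measure is $m=|\omega|_\infty\,m_f$, where
\[
m_f=L(1,\widehat H)\prod_pL_p(1,\widehat H)^{-1}|\omega|_p .
\]
On each $\bG(\A)$-orbit of a rational point, $m$ is the quotient of the Tamagawa measures of $\bG$ and of the stabilizer.

By Lang's theorem and Hensel's lemma, $B$ is a finite union of orbits $\mathcal B$ of a compact open subgroup $\mathcal K\subset\bG(\A_f)$. We may assume that $\Ht_f$ is constant on each of them. Let $\Gamma=\bG(\Q)\cap\mathcal K$.

Fix such a $\mathcal B$ and a component $Y$ with $\mathcal B\times Y\subset\bG(\A)\bY(\Q)$; the other pairs contain no rational point. By strong approximation, every $\bG(\Q)$-orbit of rational points in this adelic orbit meets $\mathcal B\times Y$, say in $y_0$. Let $\bH'$ be the stabilizer of $y_0$. It is an inner form of $\bH$. The $\Gamma$-orbits in $\bG(\Q)y_0\cap(\mathcal B\times Y)$ correspond to the finitely many double cosets
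\[
(\mathcal K\cap\bH'(\A_f))\,\bH'(\R)\backslash\bH'(\A)/\bH'(\Q).
\]
The Tamagawa number of $\bG$ is one. So the volume ratios of Proposition~\ref{p:count}, summed over these $\Gamma$-orbits, give $m_f(\mathcal B)$ times the Tamagawa number of $\bH'$.

The number of $\bG(\Q)$-orbits in the adelic orbit is the order of the Tate--Shafarevich set of $\bH$. The product of this order and the Tamagawa number is $|\Pic\bH|$, and all three are unchanged by inner twisting, see~\cite{San,Ko,PR}. The total weight is therefore $|\Pic\bH|\,m_f(\mathcal B)$.

Lemma~\ref{l:big} and Proposition~\ref{p:count} now give Theorem~\ref{t:constants}(ii) and Theorem~\ref{t:manin}. The exponent $b$ is the largest value of $\dim\cC$ over the components $Y$ which contain a rational point with finite part in $B$. The constant is
\begin{equation}\label{e:c}
c=\frac{|\Pic\bH|}{2^r}\sum_Y\Bigl(\sum_Ia_Im_I\Bigr)\int_{B(Y)}\Ht_f^{-1}\,dm_f>0 .
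\end{equation}
Here $Y$ runs over those of these components for which $\dim\cC=b$, and $B(Y)$ is the set of $y_f\in B$ with $\{y_f\}\times Y\subset\bG(\A)\bY(\Q)$.

\subsection{}
We prove Theorem~\ref{t:constants}(i). Fix a component $Y$ containing an integral point. Let $\Sigma_0$ be the fan attached, as in Section~2, to its image in $\bU(\R)$ and to $\bD$. Then $\Sigma$ is a subdivision of $\Sigma_0\times\R^r$, with coordinates $(\xi_0,\zeta)$, where $\zeta_j=l_{M_j}$.

The torus $\bH_0/\bH$ acts on $\overline\bY$ and preserves the boundary components. So $\phi_f$ is the maximum of $\phi$ over the eigencomponents of $f$. Hence $\cC$ is defined by finitely many nonconstant eigenfunctions $f_i$. If $f_i$ has character $\chi_i\in\Z^r$, then
\[
\phi_{f_i}(\xi_0,\zeta)=\phi_i^0(\xi_0)+\langle\chi_i,\zeta\rangle,
\]
where $\phi_i^0$ is given by the Newton polyhedra of a rational section of a line bundle on $\bX$. Blow up the corresponding monomial ideals and resolve toroidally. After this the $\phi_i^0$ are linear on every cone of $\Sigma_0$. We do so for all the finitely many components $Y$.

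Let $I$ be a face of $\Sigma_0$. If all the $\phi_{f_i}$ are positive at some point of $\R_{\ge0}^I\times\R^r$, then $|I|+r\le\dim\cC$. Otherwise, by Farkas' lemma, there are integers $n_i\ge0$, not all zero, with $\sum n_i\phi_{f_i}\le0$ on this cone. Then $\sum n_i\chi_i=0$, so $\prod f_i^{n_i}$ is a function on $\bU$. It has no pole along the components in $I$. It is nonconstant because $\bY$ has no nonconstant units. So $I$ is obstructed. Thus every unobstructed face satisfies $|I|+r\le\dim\cC$.

Conversely, Theorem~\ref{t:trans}(iii) gives a stable point over a face $I$ with $|I|+r=\dim\cC$. Every nonconstant $f\in\Q[\bU]$ has $\phi_f>0$ at this point, so $I$ is unobstructed. This completes the proof.

\section{An orbit without an asymptotic formula.}

We prove Proposition~\ref{p:example}. Let $F=\Q(\theta)$, and let $\theta=\theta_1,\dots,\theta_n$ be the conjugates of $\theta$. Take a quaternion algebra $\mathcal Q$ over $F$ which splits at the first real place and at no other real place. Let $\Gamma_1$ be the group of norm one elements in an order of $\mathcal Q$. Put
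\[
\bG=\SL_2\times\operatorname{Res}_{F/\Q}\SL_1(\mathcal Q),\qquad\Gamma=\SL_2(\Z)\times\Gamma_1 .
\]
With $\ell=(\theta,1)^t$, let $v=\ell\otimes\ell\otimes1\in F^2\otimes_FF^2\otimes_F\mathcal Q$. Take the maximum of the Euclidean tensor norms at the real places. Then
\[
\|(g,x)v\|=\max_j\|g\ell_j\|^2\|x_j\|,
\]
and we can normalize so that $\|x_1\|\ge1$ and $\|x_j\|=1$ for $j\ge2$. The orbit map is proper, also over $\mathbb C$. So the orbit is closed and the stabilizer is finite.

The Fuchsian lattice $\Gamma_1$ has $\asymp R^2$ elements with $\|x_1\|\le R$, for $R\ge1$. With $P=T^{1/2}$, it follows that
\[
n(T)\asymp T^2\sum\|\gamma\ell_1\|^{-4},
\]
where the sum is over $\gamma\in\SL_2(\Z)$ with $\max_j\|\gamma\ell_j\|\le P$. Let $\delta(P)$ be the least value of $P\|\gamma\ell_1\|$ in this range. Since $\det\gamma=1$, we have $\delta(P)\gg1$. Comparison with Haar measure shows that $O(P\rho)$ of these matrices have $\|\gamma\ell_1\|\le\rho$. Summing dyadically gives
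\[
T^4\delta(P)^{-4}\ll n(T)\ll T^4\delta(P)^{-3}\ll T^4 .
\]

Let $p_k/q_k$ be the convergents of $\theta$. Let $\gamma_k\in\SL_2(\Z)$ have rows $(q_k,-p_k)$ and $\pm(q_{k-1},-p_{k-1})$. Then $\|\gamma_k\ell_1\|\asymp q_k^{-1}$, and $T_k:=\max_{j\ge2}\|\gamma_k\ell_j\|^2\asymp q_k^2$. All the vectors $(\gamma_k,x)v$ with $\|\gamma_k\ell_1\|^2\|x_1\|\le T_k$ have norm exactly $T_k$, and there are $\gg T_k^4$ of them. So $n(T)$ jumps by a fixed positive proportion at each $T_k$. It cannot be asymptotic to a continuous function.

Finally, $n(T)\gg T^4$ if and only if $\delta$ is bounded. If the partial quotients of $\theta$ are bounded, the matrices $\gamma_k$ show that $\delta$ is bounded. Conversely, if $\delta$ is bounded, the unimodular lattices $\{(P(q\theta-p),q/P):p,q\in\Z\}$ have bounded bases for all large $P$. They then have no short vectors, and so $\theta$ is badly approximable.

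\end{document}
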